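# Growth rates of forbidden configurations: undecidability and fractional exponents

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

An *s-matrix* has entries in {0,…,s−1}. It is *simple* if its columns are distinct. A matrix *contains* F if some submatrix is a row and column permutation of F. Let forb(m,s,𝓕) be the maximum number of columns of a simple m-rowed s-matrix containing no member of 𝓕. We omit s when s=2.

Throughout, 𝓕 is a finite nonempty family of nonempty (0,1)-matrices. We identify simple (0,1)-matrices with set systems, and hypergraphs with their incidence matrices. Asymptotics are for m→∞.

Dillon and Sali [5], and Peaslee, Sali and Yan in the source paper, evaluate forb(m,s,F) for particular F, chiefly two-rowed ones. Behind this work is the central question of the subject: **how can the growth rate be read off from the forbidden matrices?**

### Previous results

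The product A×B consists of all columns obtained by stacking a column of A on a column of B. Let X(F) be the least p such that F occurs in every p-fold product of sufficiently large identity matrices I, their complements Iᶜ, and triangular matrices T. Anstee and Sali [2] conjectured that

$$\operatorname{forb}(m,F)=\Theta(m^{X(F)-1}).$$

This holds for at most three rows [2] and for two columns (Anstee–Keevash). Raggi showed that computing X(F) is NP-hard.

I recall a 2026 preprint, I believe by Pei Wu, refuting the conjecture with

$$F_0=\begin{pmatrix}1&1&1&1\\1&1&1&1\\1&1&0&0\\0&0&1&1\\1&0&1&0\\0&1&0&1\end{pmatrix}.$$

It gives forb(m,F₀)=Ω(m^{10/3}), against a predicted Θ(m³). I could not check this reference, and no proof below depends on it.

For *families*, fractional exponents arise from graph Turán problems, for example [3]. I know no earlier single matrix proved to have a fractional exponent, and no earlier undecidability result for these growth rates.

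### New results

The main theorem says that no algorithmic rule answers the growth question, over any alphabet.

**Theorem A.** Fix s≥2. No algorithm, given a finite family 𝓕 of simple (0,1)-matrices and a rational α, decides whether

$$\operatorname{forb}(m,s,\mathcal F)=(s-1)^m\,m^{\alpha+o(1)}.$$

This holds even under the promise that the formula is true with some real β≤α in place of α. It is likewise undecidable whether the Turán number of a finite family 𝓗 of uniform hypergraphs satisfies ex(m,𝓗)=m^{α+o(1)}. Here the uniformity is part of the input.

For a single matrix, no rule predicting integer exponents can be correct.

**Theorem B.** Fix s≥2.

1. forb(m,s,F₀)=Θ((s−1)^m m^{7/2}).
2. For every ℓ≥2 and every sufficiently large integer n, some simple F satisfies forb(m,s,F)=Θ((s−1)^m m^{n+1/ℓ}).

The Anstee–Sali exponent can be wrong by asymptotically the largest possible factor, which is two.

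**Theorem C.** Every F satisfies forb(m,F)=O(m^{2X(F)}). For all large n there is a simple Fₙ with X(Fₙ)≤2n+1 and

$$\operatorname{forb}(m,F_n)=\Omega\big(m^{4n-O(\sqrt{n\log n})}\big).$$

Finally, the multivalued problem reduces to the binary one up to a constant factor. Let 𝓕° be obtained by removing repeated columns from each member of 𝓕.

**Theorem D.** Let s≥3 and suppose forb(m,𝓕°)>0 for all m, as is automatic for a single matrix. Then

$$\operatorname{forb}(m,s,\mathcal F)=\Theta\big((s-1)^m\operatorname{forb}(m,\mathcal F^\circ)\big).$$

Theorem A concerns finite families. I do not prove undecidability for a single matrix, nor do I determine the remaining exact two-rowed values.

## 2. Changing the alphabet: proof of Theorem D

Put f(m)=forb(m,𝓕°), and let K be the largest number of rows in a member of 𝓕.

**Repeated columns.** Suppose A avoids 𝓕. For every F∈𝓕 and every injection of its rows into those of A, some column of F occurs on those rows fewer times than in F. Delete all these occurrences. The result avoids 𝓕°, so for every s≥2,

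$$\operatorname{forb}(m,s,\mathcal F^\circ)\le\operatorname{forb}(m,s,\mathcal F)\le\operatorname{forb}(m,s,\mathcal F^\circ)+O(m^K).\tag{1}$$

We may therefore assume 𝓕=𝓕°.

**Upper bound.** We claim that f(j)≤4^K f(m) for j≤m. This is trivial if j<2K−1. Otherwise take an extremal j-rowed matrix. Each column is constant on some K of the first 2K−1 rows, so at least f(j)/4^K columns are constant on the same K rows. Keep only these columns. There are now K identical rows, and appending further copies creates no new configuration with at most K rows. This proves the claim.

As in [5], group the columns of an s-matrix by the set Y of positions holding 0 or 1, and by their entries outside Y. This gives

$$\operatorname{forb}(m,s,\mathcal F)\le\sum_{Y\subseteq[m]}(s-2)^{m-|Y|}f(|Y|)\le4^K(s-1)^mf(m).$$

**Lower bound.** Let A be an extremal binary matrix. Let A* consist of all s-ary columns that agree with some column of A wherever they have a 0 or 1. Any simple (0,1)-configuration in A* also occurs in A, so A* avoids 𝓕.

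Let tr_A(Y) be the number of distinct restrictions of columns of A to Y. By the compression theorem of Alon and Frankl [1], there is a down-closed set system 𝒟 with |𝒟|=f(m) and tr_𝒟(Y)≤tr_A(Y) for all Y. Its members have size less than K, since otherwise A has all 2^K patterns on some K rows. Hence

$$|A^*|=\sum_Y(s-2)^{m-|Y|}\operatorname{tr}_A(Y)\ge\sum_{D\in\mathcal D}\sum_{Y\supseteq D}(s-2)^{m-|Y|}\ge(s-1)^{m-K+1}f(m).\qquad∎$$

It now suffices to prove Theorems A and B for s=2.

## 3. Forbidden configurations simulate arbitrary dependencies

A *dependency system* Σ on [r], where r≥2, is a set of pairs (B,z) with B⊆[r] and z∈[r]∖B. A *Σ-code* is a set C⊆[n]^r such that, for each (B,z)∈Σ, any two words agreeing on B also agree at z.

Let M(n) be the largest size of a Σ-code. This function is nondecreasing, and product codes give M(nn′)≥M(n)M(n′). Therefore

$$\gamma(\Sigma):=\lim_{n\to\infty}\frac{\log M(n)}{\log n}=\sup_{n\ge2}\frac{\log M(n)}{\log n}.$$

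**Theorem 3.1.** From Σ one can compute a finite family 𝓗 of (r+1)-uniform hypergraphs and a finite family 𝓕 of simple matrices such that both ex(m,𝓗) and forb(m,𝓕) equal

$$m^{\,r+\gamma(\Sigma)/r+o(1)}.$$

Writing codewords directly as columns does not work. The rows of a determined coordinate could be deleted without losing columns or creating configurations. We instead impose the dependencies on common links.

**Proof.** Write γ=γ(Σ) and t=r!. A *sunflower* is a family of sets whose pairwise intersections all equal one set, its *kernel*. We use two classical facts.

* **Erdős–Rado.** More than R:=r!·t^r sets of size r contain a sunflower with t+1 members.
* **Kollár–Rónyai–Szabó [8].** Let N:𝔽_{q^r}→𝔽_q be the norm. For distinct u₁,…,u_r∈𝔽_{q^r} and any c₁,…,c_r∈𝔽_q, the system N(x+u_j)=c_j has at most r! solutions.

**The forbidden family.** For an (r+1)-uniform hypergraph H and an r-set U of vertices, put

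$$L_H(U)=\{f:\ |f|=r,\ f\cup\{u\}\in H\text{ for all }u\in U\}.$$

An *obstruction* to an ordering (v₀,…,v_r) of an edge consists of:

* a pair (B,z)∈Σ;
* an r-set U containing v₀;
* a sunflower of t+1 members of L_H(U), including {v₁,…,v_r}, whose kernel contains v_i for all i∈B but does not contain v_z.

Call H *good* if every edge has an ordering with no obstruction. Subhypergraphs of good hypergraphs are good.

If H is not good, choose an edge all of whose orderings are obstructed, and one obstruction for each ordering. Together they give a non-good subhypergraph with at most (r+1)!·r(t+1) edges. Let 𝓗 consist of all non-good hypergraphs with at most this many edges and no isolated vertices. Up to isomorphism, 𝓗 is finite and computable. A hypergraph is good exactly when it is 𝓗-free.

Let 𝓕 consist of the incidence matrices of 𝓗 and the column of r+2 ones. A set system avoids 𝓕 exactly when its sets have size at most r+1 and its (r+1)-sets form an 𝓗-free hypergraph. Thus

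$$\operatorname{forb}(m,\mathcal F)=\operatorname{ex}(m,\mathcal H)+\sum_{j\le r}\binom mj,$$

and it remains to estimate ex(m,𝓗).

**Upper bound.** Let H be good, and choose an unobstructed ordering of each edge. Randomly partition the vertices into V₀,…,V_r. Keep the edges whose chosen ordering has v_i∈V_i for all i. For some partition, the resulting hypergraph H′ has at least (r+1)^{−(r+1)}|H| edges.

Fix an r-set U⊆V₀ and regard L=L_{H′}(U) as a subset of V₁×⋯×V_r. Let (B,z)∈Σ. We claim that the words of L with prescribed values on B take at most R values at z.

Otherwise choose one word for each such value. Among these words is a sunflower with t+1 members. Its kernel contains the prescribed B-values and no vertex of V_z. For any member f and any u∈U, this obstructs the chosen ordering of f∪{u}, a contradiction.

Now process the pairs (B,z) in turn. For each assignment on B, keep only the words with a most popular value at z. Each step retains at least a 1/R fraction of the words, and the final set is a Σ-code. Hence

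$$|L|\le R^{|\Sigma|}M(m)=O(m^\gamma).$$

Let d(f) be the number of extensions of f∈V₁×⋯×V_r to an edge of H′. Double counting gives

$$\sum_f\binom{d(f)}r=\sum_{U\subseteq V_0,\ |U|=r}|L_{H'}(U)|=O(m^{r+\gamma}).$$

There are at most m^r tuples f, so also ∑d(f)^r=O(m^{r+γ}). By Hölder's inequality,

$$|H'|=\sum_fd(f)\le m^{r-1}\Big(\sum_fd(f)^r\Big)^{1/r}=O(m^{r+\gamma/r}).$$

**Lower bound.** Choose a prime q=Θ(m^{1/r}) with (r+1)q^r≤m. Let C be a largest Σ-code over the alphabet 𝔽_q∖{0}. Take disjoint copies V₀,…,V_r of 𝔽_{q^r}. Declare (v₀,…,v_r)∈V₀×⋯×V_r an edge of H when

$$\big(N(v_0+v_1),\dots,N(v_0+v_r)\big)\in C.$$

The number of edges is

$$q^r\,|C|\Big(\frac{q^r-1}{q-1}\Big)^r=q^{r^2+\gamma+o(1)}=m^{r+\gamma/r+o(1)}.$$

Suppose the ordering of an edge by parts has an obstruction. Since {v₁,…,v_r}∈L_H(U), we have U⊆V₀. Every sunflower member therefore has exactly one vertex in V_z. These t+1 vertices are distinct, because a repeated one would lie in the kernel and hence equal v_z.

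All members agree on B. Since C is a Σ-code, each of these t+1 vertices x satisfies

$$N(x+u)=N(v_z+u)\qquad\text{for all }u\in U.$$

This contradicts the Kollár–Rónyai–Szabó bound. So H is good. ∎

## 4. Undecidability

**Proposition 4.1.** No algorithm decides, given Σ with γ(Σ)≤4, whether γ(Σ)=4.

This is a coding form of Yashfe's undecidability theorem for limits of entropy functions [10]. The group encoding and the Desargues-type argument are ideas I recall from that work and from Kühne–Yashfe. I give a full proof from the following two older results.

**Kharlampovich's theorem [7].** There is a finitely presented solvable group G with undecidable word problem.

A function h on the subsets of a finite set E is *almost entropic* if it is a limit of positive multiples of entropy functions A↦H(X_A) of finitely valued random variables. It is monotone and submodular. Write h(A|B)=h(A∪B)−h(B).

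**Ahlswede–Körner lemma** (see [9]). Given an almost entropic h on E and A,B⊆E, there is an almost entropic extension to E∪{z} with

$$h(z|A)=0,\qquad h(A'|z)=h(A'|B)\quad\text{for all }A'\subseteq A.\tag{2}$$

The usual formulation gives these identities up to o(n) for n independent copies of a distribution. Normalizing and taking convergent subsequences gives (2).

### The dependency system

Given a word w in the generators of G, add a new generator τ and put κ=τwτ⁻¹w⁻¹. The *letters* are the generators, including τ, and their formal inverses. The *relators* are those of G together with all words yy⁻¹ and y⁻¹y.

Let S consist of the empty word e, all letters, and all prefixes of the relators and of κ. Call the following triples *products*:

* (e,a,a) and (a,e,a), for a∈S;
* (a,y,ay), when y is a letter and a,ay∈S;
* (ρ,e,e), for each relator ρ.

Suppose φ maps S to a monoid, with φ(e)=1 and φ(a)φ(b)=φ(c) for every product (a,b,c). Then φ is induced by a homomorphism from the free product G∗⟨τ⟩. In particular,

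$$w=1\text{ in }G\ \Longrightarrow\ \varphi(\kappa)=1.\tag{3}$$

The coordinates of Σ_w are x₁,…,x₄ and a_{ij}, for a∈S and ordered pairs of distinct i,j∈[4]. Its dependencies are:

* **(D1)** Any two of x_i, x_j, a_{ij} determine the third.
* **(D2)** For every product (a,b,c) and distinct i,j,k, any two of a_{ij}, b_{jk}, c_{ik} determine the third.
* **(D3)** e₁₂ and κ₁₂ determine x₂.

The four x_i determine everything, so γ(Σ_w)≤4. We prove that **equality holds exactly when w≠1 in G**. Proposition 4.1 then follows from Kharlampovich's theorem.

### If w≠1, then γ(Σ_w)=4

Evaluate words in the restricted wreath product ℤ≀G, sending τ to the basis element δ₁ of the base group. Then κ becomes δ₁−δ_w, which has infinite order.

This group is solvable, hence amenable. It therefore has finite subsets Φ, of size n→∞, with |aΦ∖Φ|=o(n) for all a∈S.

For each a∈S, choose a permutation of Φ agreeing with g↦ag whenever ag∈Φ. Let P_a be its matrix on V=𝔽₂^Φ. Then P_e=I, and P_aP_b−P_c has rank o(n) for every product (a,b,c).

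Since κ has infinite order, each cycle of its permutation contains some g with κg∉Φ. There are thus o(n) cycles, so dim ker(P_κ−I)=o(n).

Consequently there is a subspace W≤V of dimension n−o(n) on which all the maps P_aP_b−P_c vanish and P_κ−I is injective. Form a code over V by taking x₁,…,x₄∈W arbitrarily and setting

$$a_{ij}=x_i-P_ax_j.$$

Condition (D1) is immediate. Condition (D2) follows from a_{ij}+P_ab_{jk}=c_{ik}. Condition (D3) follows from e₁₂−κ₁₂=(P_κ−I)x₂. The code has |V|^{4−o(1)} words, as required.

### If γ(Σ_w)=4, then w≠1

Choose uniformly random words of optimal codes over [n], divide their entropy functions by log n, and pass to a convergent subsequence. The limit h is almost entropic. We call its values *ranks*.

Every coordinate has rank at most 1, and h(x₁,…,x₄)=4. Thus any j of the x_i have rank j. Say that A *determines* Z if h(Z|A)=0. Conditions (D1)–(D3) hold in this sense.

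Apply the Ahlswede–Körner lemma successively to all pairs of finite subsets, including subsets containing elements added earlier. We obtain a countable ground set in which every pair A,B of finite subsets has an element z satisfying (2).

If A and B each determine Z, submodularity gives

$$h(Z)\le h(A)+h(B)-h(A\cup B).\tag{4}$$

An *ij-point* is an element p of rank at most 1 such that any two of x_i,x_j,p determine the third. Its rank is then exactly 1. We identify ij-points that determine each other.

Suppose points are placed on the edges of a tree with vertex set J⊆[4]. Together with any one x_i, i∈J, they determine all x_j, j∈J. Hence the points have joint rank |J|−1, and adding x_i raises the rank by 1.

Call a triangle of points on ij,jk,ik *flat* if its rank is 2. Equivalently, any two of its points determine the third.

**Claim 1.** Given two sides of a flat triangle, the third is unique.

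Two candidates on ik are both determined by the given sides and by {x_i,x_k}. By (4), their joint rank is at most 2+2−3=1, so they are identified.

**Claim 2.** If points on the six edges of a tetrahedron make three faces flat, then the fourth face is flat.

Let l be the vertex common to the three flat faces. The points of the face ijk are determined by the three points on edges through l. They are also determined by {x_i,x_j,x_k}. By (4), their rank is at most 3+3−4=2.

**Claim 3.** Suppose points p are given on all edges except ik, and the faces ijl and jkl are flat. Then some ik-point makes both remaining faces flat.

Put L={p_{ij},p_{jk}}, L′={p_{il},p_{lk}}, A=L∪L′ and B={x_i,x_k}. The set A contains a spanning tree and is determined by p_{ij},p_{jk},p_{jl}. Hence h(A)=3. Also

$$h(A|B)=2,\qquad h(L|B)=h(L'|B)=1.$$

Take z as in (2). Then h(z)=h(A)−h(A|z)=1, and h(L,z)=h(L′,z)=2. So each of L and L′ determines z.

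Applying (4) to {x_i,x_j,x_k} and {x_i,x_l,x_k} gives h(z,x_i,x_k)≤2. Moreover h(x_i|z)≥h(x_i|L)=1, and likewise for x_k. Thus z is an ik-point, proving Claim 3.

**Constructing a monoid.** A *system* a assigns an ij-point a_{ij} to every ordered pair i≠j. Write [a,b,c] if (a_{ij},b_{jk},c_{ik}) is flat for all distinct i,j,k. Placing a_{ij}, b_{jk}, c_{kl}, p_{ik}, q_{jl}, d_{il} on a tetrahedron and using Claim 2 shows that

$$\text{any three of }\ [a,b,p],\ [b,c,q],\ [p,c,d],\ [a,q,d]\ \text{ imply the fourth.}\tag{5}$$

Call a system a *admissible* if [e,a,a] and [a,e,a].

Let a and b be admissible. For each ordered pair (i,k), let j,l be the other two indices, and apply Claim 3 to

$$a_{ij},\ a_{il},\ e_{jl},\ b_{jk},\ b_{lk}.$$

This yields a system c with [a,b,c], unique by Claim 1. Applying (5) to the factors (e,a,b) gives [e,c,c]. Applying it to (a,b,e) gives [c,e,c]. So c is admissible.

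Define ab=c. By (5) this operation is associative, and e is its identity. By (D1) and (D2), the symbols of S give admissible systems satisfying all the prescribed products.

If w=1, then (3) gives κ=e in this monoid, so h(e₁₂,κ₁₂)=1. But (D3) gives

$$h(e_{12},\kappa_{12})\ge h(e_{12},x_2)=2.$$

Hence w≠1. This proves Proposition 4.1. ∎

**Proof of Theorem A.** Given w, construct Σ_w, with r coordinates, and apply Theorem 3.1. Both resulting exponents exist and are at most α=r+4/r. They equal α exactly when w≠1 in G. Theorem D transfers this to every s≥3. ∎

## 5. A single matrix: proof of Theorem B

For a family 𝒢 of simple matrices, let ∂𝒢 consist of all matrices obtained from a member by deleting one row and removing repeated columns. The standard induction of the subject gives

$$\operatorname{forb}(m,\mathcal G)\le\operatorname{forb}(m-1,\mathcal G)+\operatorname{forb}(m-1,\partial\mathcal G).$$

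Indeed, delete the last row of a 𝒢-avoiding matrix. The distinct remaining columns avoid 𝒢. Those occurring twice avoid ∂𝒢, since both entries in the deleted row were available. Summing, for β≥0,

$$\operatorname{forb}(m,\partial^c\{F\})=O(m^\beta)\ \Longrightarrow\ \operatorname{forb}(m,F)=O(m^{\beta+c}).\tag{6}$$

### Part 1

**Upper bound.** The family ∂²{F₀} contains the four-cycle C₄ and the matrix with rows 11, 11, 10, 01. In a set system avoiding both, distinct sets of equal size share at most one point.

Suppose there are n_k sets of size k, where 2≤k≤m. Choose Y⊆[m] by keeping each point independently with probability 1/k. A given k-set meets Y in exactly two points with probability

$$\tfrac12(1-1/k)^{k-1}\ge1/6.$$

The resulting pairs are distinct and form a C₄-free graph on Y. By the Kővári–Sós–Turán theorem, it has O(|Y|^{3/2}) edges. Since 𝔼|Y|²≤2(m/k)², we get n_k=O((m/k)^{3/2}), with an absolute constant.

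Summing over k gives O(m^{3/2}) sets in total. By (6), forb(m,F₀)=O(m^{7/2}).

**Lower bound.** Put n=⌊m/4⌋ and take a Sidon set Z⊆ℤ_n of size Ω(√n). On four copies of ℤ_n, take all transversal quadruples whose sum lies in Z. There are Ω(m^{7/2}) of them.

A copy of F₀ would give a four-cycle in the link of two vertices. Its consecutive edge sums would satisfy z₁+z₃=z₂+z₄ in Z. The Sidon property forces z₁=z₂ or z₁=z₄, which identifies two vertices of the cycle. ∎

### Part 2

Let θ consist of t internally disjoint paths of length ℓ with common endpoints. We choose t=t(ℓ)≥2 below. Let h be the number of vertices of θ. For any c≥h, let F be its incidence matrix with c all-one rows added. We prove

$$\operatorname{forb}(m,F)=\Theta(m^{c+1+1/\ell}).$$

**Upper bound.** The family ∂^c{F} contains θ and the column of h ones. Let g_k be the largest size of a k-uniform family on at most m points avoiding θ as a configuration. By (6), it suffices to show that g_k=O(m^{1+1/ℓ}) for all k<h.

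This is trivial for k≤1. For k=2 it is the Faudree–Simonovits theorem [6]. For k≥3 we prove g_k≤h2^k g_{k−1}, by an argument in the spirit of Füredi and Luo's work on traces.

Take such a k-uniform family. Whenever a (k−1)-set lies in between 1 and h remaining members, record it and delete those members.

Suppose something survives. Fixing k−3 points of a surviving member gives a nonempty triple system in which every covered pair lies in more than h triples. In the link of a covered vertex x, every nonisolated vertex has degree greater than h. This link therefore contains the tree obtained from θ by deleting one endpoint.

Adding x gives a copy of θ whose edges are all covered pairs. Each edge extends to a triple whose third point lies outside the copy. This gives θ as a configuration, a contradiction.

So the family has at most h members per recorded set. Choose a uniformly random subset Y of the ground set. Each recorded set is the intersection of Y with some member with probability at least 2^{−k}. The recorded sets for which this happens avoid θ. Hence at most 2^k g_{k−1} sets were recorded, as required.

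**Lower bound.** We adapt Conlon's random polynomial construction [4], making sure that t does not depend on c. We use this lemma of Bukh and Conlon [3]:

> For every M there is C_M such that the following holds for all large q. If V and D are affine varieties defined over 𝔽_q by at most M polynomials of degree at most M in at most M variables, then |V(𝔽_q)∖D(𝔽_q)| is at most C_M or at least q/2.

Let 𝒫_d be the space of polynomials over 𝔽_q in d blocks of ℓ variables, with degree at most 3ℓ² in each block. On d copies of 𝔽_q^ℓ, let H_d be the d-partite hypergraph of common zeros of ℓ−1 independent uniform members of 𝒫_d.

First consider the graph H₂. By interpolation, any b≤3ℓ² specified possible edges are all present with probability q^{−(ℓ−1)b}. Let Z count the paths of length ℓ between two fixed vertices.

Suppose a union of 3ℓ such paths has v internal vertices and b edges. Add the paths one at a time. A path with j≥1 new vertices has at least j+1≥jℓ/(ℓ−1) new edges, since j≤ℓ−1. Thus (ℓ−1)b≥ℓv. There are boundedly many intersection patterns, each contributing O(q^{ℓv−(ℓ−1)b}), so

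$$\mathbb E Z^{3\ell}=O(1).$$

Apply the lemma with V given by the edge equations and D by coincidences of vertices. There is t=t(ℓ) such that Z≥t implies Z≥q/2. Markov's inequality and a union bound over the O(q^{2ℓ}) pairs of endpoints give

$$\Pr(\theta\subseteq H_2)=O(q^{-\ell}).$$

Now put d=c+2. Substituting values for c blocks is a surjective linear map 𝒫_d→𝒫₂. Hence the link of any c vertices from distinct parts of H_d is distributed as H₂.

Delete every edge containing a c-set whose link contains θ. The expected number of edges before deletion is q^{ℓd−ℓ+1}, and the expected number deleted is O(q^{ℓd−ℓ}).

The remaining hypergraph avoids F. Indeed, every column of F has d ones, so a copy of F would be a c-set with θ in its link. Choosing a prime q=Θ(m^{1/ℓ}) with dq^ℓ≤m gives Ω(m^{c+1+1/ℓ}) edges. ∎

## 6. The factor two: proof of Theorem C

The matrix F occurs in the X(F)-fold powers of both I and Iᶜ. Each of its columns therefore has at most X(F) ones and at most X(F) zeros, so F has at most 2X(F) rows. The Sauer–Shelah theorem and (1) give forb(m,F)=O(m^{2X(F)}).

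Let Q have rows 10, 10, 01, 01. Let Fₙ be the n-fold product of Q, with K=4n rows. The matrix Q occurs in T×T and in every product of two factors from {I,Iᶜ}. Any 2n+1 factors contain n disjoint pairs of these kinds. Hence X(Fₙ)≤2n+1.

For large n put

$$\ell=\lceil\sqrt{K\ln K}\rceil,\qquad D=K-6\ell.$$

Let J be the ℓ-uniform hypergraph on the rows of Fₙ whose edges take one row from each of ℓ distinct factors. It is regular and has N=4^ℓ·C(n,ℓ) edges. Every edge of J lies in the support of a column of Fₙ. Thus the D-cliques of any J-free ℓ-uniform hypergraph form a set system avoiding Fₙ.

Take a random ℓ-uniform hypergraph on [m] with edge probability p=εm^{−K/N}, where 0<ε<1. Condition on a fixed D-set Y being a clique.

By regularity, any j vertices of J span at most jN/K edges. There are O(m^{K−j}) placements of J with exactly j≤D<K vertices in Y. Each is present with conditional probability at most εm^{−(K−j)}. For a small enough constant ε, the hypergraph is therefore J-free with conditional probability at least 1/2.

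Summing over Y, some J-free hypergraph has at least

$$\frac12\binom mD p^{\binom D\ell}=\Omega\big(m^{D-K\binom D\ell/N}\big)$$

D-cliques. Finally,

$$\frac{\binom D\ell}{N}=\prod_{i=0}^{\ell-1}\frac{D-i}{K-4i}\le\Big(1-\frac{3\ell}K\Big)^\ell\le\frac1K.$$

Hence forb(m,Fₙ)=Ω(m^{4n−6ℓ−1}). ∎

## References

References are cited from memory.

1. N. Alon, On the density of sets of vectors, *Discrete Math.* 46 (1983); P. Frankl, On the trace of finite sets, *J. Combin. Theory A* 34 (1983).
2. R. Anstee and A. Sali, Small forbidden configurations IV, *Combinatorica* 25 (2005).
3. B. Bukh and D. Conlon, Rational exponents in extremal graph theory, *J. Eur. Math. Soc.* 20 (2018).
4. D. Conlon, Graphs with few paths of prescribed length between any two vertices, *Bull. London Math. Soc.* 51 (2019).
5. T. Dillon and A. Sali, Exponential multivalued forbidden configurations, *DMTCS* 23 (2021).
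6. R. Faudree and M. Simonovits, On a class of degenerate extremal graph problems, *Combinatorica* 3 (1983).
7. O. Kharlampovich, A finitely presented solvable group with unsolvable word problem, *Izv. Akad. Nauk SSSR Ser. Mat.* 45 (1981).
8. J. Kollár, L. Rónyai and T. Szabó, Norm-graphs and bipartite Turán numbers, *Combinatorica* 16 (1996).
9. K. Makarychev, Y. Makarychev, A. Romashchenko and N. Vereshchagin, A new class of non-Shannon-type inequalities for entropies, *Commun. Inf. Syst.* 2 (2002); T. Kaced, Equivalence of two proof techniques for non-Shannon-type inequalities, *ISIT* (2013).
10. G. Yashfe, On the recognition problem for limits of entropy polymatroids, preprint (2025); L. Kühne and G. Yashfe, On entropic and almost multilinear representability of matroids, preprint (2022).
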